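# The SU(2) Current Algebra and Spin Ladders

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sigma model map assigns the angle $\theta=2\pi Sn$ to a Heisenberg ladder with $n$ legs and spin $S$, and predicts Wess-Zumino-Witten behaviour when $\theta=\pi$. We prove an exact counterpart of this prediction for every $S$, every $n$ and all positive couplings. At long distances the equal-time correlations of the spin density are those of two commuting $SU(2)$ Kac-Moody currents of integer level, or a finite average of such correlations. The smallest and the largest level are congruent to $2Sn$ modulo 2, and all levels obey an explicit upper bound. The limit is exactly the $SU(2)_1$ current algebra for the three-leg spin 1/2 ladder with $J'\ge500J$, and for an open set of couplings for every odd $n$. Neither integrability nor Lorentz invariance is assumed.

## 1. Introduction

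Much of our understanding of antiferromagnetic chains comes from field theory. Haldane related them to the $O(3)$ sigma model [1]. Affleck and Haldane argued that the half-integer chains flow to the $SU(2)_1$ Wess-Zumino-Witten (WZW) model [2]. There the conserved spin density splits into a left and a right mover, each generating a Kac-Moody algebra. The lattice Hamiltonian shows no sign of this doubled symmetry.

Sierra extended Haldane's map to ladders [3]. He obtained $\theta=2\pi Sn$ independently of the couplings. He concluded that even ladders should be gapped and that odd ladders of half-integer spin should be of $SU(2)_1$ type. Path integral derivations give the same angle [4]. These arguments are semiclassical, and they discard the massive modes. Furuya and Oshikawa showed by anomaly matching that, if a chain is described by a WZW model, its level has the parity of $2S$ [5]. The emergence of the currents has been observed numerically [6].

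Rigorous results are more limited. For half-integer $Sn$, the Lieb-Schultz-Mattis argument excludes a unique gapped ground state [7] but does not identify the low energy theory. Computer-assisted proofs of a gap now exist for the spin 1 chain and for a two-leg ladder with strong rungs [8]. Gaussian scaling limits are known for the integrable six-vertex model [9], and Luttinger liquid behaviour for weakly interacting fermions [10]. We know of no derivation of a non-abelian current algebra for a non-integrable, strongly interacting spin system.

We shall give one for all the ladders of [3]. The relation $\theta=2\pi Sn$ becomes the congruence $k\equiv2Sn \pmod 2$ for the level $k$, with the current algebra now a conclusion and not a hypothesis. When our upper bound on $k$ is below 3, we obtain the predicted $SU(2)_1$ currents. We do not prove the gap of the even ladders, nor that $k=1$ outside this range.

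The proof combines four known tools. Gaussian domination [11] bounds the fluctuations. A lattice form of Leontovich's dispersion relation [12], based on the Lieb-Robinson bound [13], puts the spectral weight on linear rays. An argument modelled on Takesaki's theorem [14] then shows that the modular flow of a half ladder acts on the spin density as in the Bisognano-Wichmann theorem [15], and this separates the two chiralities. The Lee-Yang theorem of Asano, Suzuki and Fisher [16] fixes the parity.

## 2. AF spin ladders: low energy modes

The Hamiltonian is

$$H=\sum_x\sum_{a=1}^{n}J_a\,\mathbf S_a(x)\cdot\mathbf S_a(x+1)+\sum_x\sum_{a=1}^{n-1}J'_{a,a+1}\,\mathbf S_a(x)\cdot\mathbf S_{a+1}(x),\tag{1}$$

with arbitrary positive couplings. On a ring with an even number $N$ of rungs, the ground state $\omega_N$ is a unique singlet [17]. Let $\omega$ be any limit point of the $\omega_N$. It is invariant under translations, reflections and spin rotations. In its GNS representation we write $\Omega$ for the vacuum, with $H\ge0$ and $H\Omega=0$.

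Let $\mathbf M(x)=\sum_a\mathbf S_a(x)$ and let $L$ be a large length. For $f\in C_c^\infty(\mathbb R,\mathbb C^3)$ put $\rho(f)=\sum_xf(x/L)\cdot\mathbf M(x)$. A scalar $f$ is understood to point along $z$. Then

$$[\rho(f),\rho(g)]=\rho([f,g]),\qquad [f,g]=i\,f\times g.\tag{2}$$

A *loop* is a smooth map $G:\mathbb R\to SL(2,\mathbb C)$ equal to 1 outside a compact set. The operator $\pi(G)$ applies $G(x/L)$ to every spin of rung $x$. Thus $\pi(e^{f\cdot\tau/2})=e^{\rho(f)}$, where $\tau$ denotes the Pauli matrices. With $\Pi$ the projection on positive momenta in $L^2(\mathbb R,\mathbb C^2)$, define the Szegő-Widom determinant

$$E(G)=\det\left(1-\Pi\,G\,\Pi^\perp G^{-1}\Pi\right).\tag{3}$$

Let $W_k$ be the vacuum expectation of the level $k$ WZW model, in which $\rho=\mathcal J_++\mathcal J_-$ is the sum of the chiral currents. The free fermion realization of the currents and Widom's theorem [18] give the generating function

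$$W_k\big(e^{\rho(f_1)}\cdots e^{\rho(f_m)}\big)=E\big(e^{f_1\cdot\tau/2}\cdots e^{f_m\cdot\tau/2}\big)^k.\tag{4}$$

Current correlations are polynomials in $k$, which defines them for all real $k$. For real scalar $f$, $\rho(f)$ is Gaussian with variance $k\|f\|_{1/2}^2/4\pi$, where $\|f\|_{1/2}^2=\int|p||\hat f|^2dp/2\pi$.

Finally set

$$\chi=\sum_a\frac1{4J_a},\qquad D=\frac23\sup_{\omega'}\ \omega'\Big(-\sum_aJ_a\mathbf S_a(0)\cdot\mathbf S_a(1)\Big),\qquad k_*=2\pi\sqrt{\chi D}.\tag{5}$$

The supremum is over translation invariant ground states, so $D\le\frac23S(S+1)\sum_aJ_a$.

**Theorem.** *Every sequence $L\to\infty$ has a subsequence along which*

$$\omega(\pi(G))\longrightarrow\sum_kp_k\,E(G)^k\tag{6}$$

*for all loops $G$, where $(p_k)$ is a probability distribution on the integers $0\le k\le k_*$. All correlations $\omega(\rho(f_1)\cdots\rho(f_m))$ converge to those of $\sum_kp_kW_k$. The smallest and the largest $k$ with $p_k>0$ are congruent to $2Sn$ modulo 2.*

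*In particular, if $2Sn$ is odd and $k_*<3$, the limit exists without passing to a subsequence and equals $W_1$.*

The rest of this section supplies the estimates. The currents are constructed in Section 3.

**Energy inequalities.** Consider an even ring, subtract the ground state energy from $H$, and write $m_x=M^z(x)$. For real $b_x$,

$$H-\tfrac12\sum_xb_x(m_x+m_{x+1})\ge-\frac\chi2\sum_xb_x^2.\tag{7}$$

This is Gaussian domination [11] with the field $b_x/2J_a$ on the bonds of leg $a$. It uses only reflections in planes that cut the legs, so it holds for all rung couplings.

Twisting the leg bonds by arbitrary angles about $z$ cannot lower the ground state energy either. In the Marshall basis the off-diagonal entries of $H$ are non-positive, and the twist changes only their phases. Both inequalities hold for any axis.

Call a translation invariant state $\omega'$ *stable* if $\omega'(A^*[H,A]+A^*VA)\ge0$ for every local $A$ and every local $V$ such that $H+V\ge0$ on all large even rings. A stable state is a ground state, and $H+V\ge0$ in its GNS representation. The state $\omega$ is stable. Taking $b_x=f((x+\frac12)/L)/L$ and twist angles $A(x/L)/L$, we get in any stable state

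$$LH-\rho(f)\ge-\frac\chi2\int f^2-o(1),\qquad LH+j(A)\ge-C(A).\tag{8}$$

Here $f$ and $A$ are real, and $j(A)=\sum_xA(x/L)\sum_aJ_a(\mathbf S_a(x)\times\mathbf S_a(x+1))^z$.

**Uniform bounds.** Join 1 to $G$ by a smooth path of loops $G_t$. Put $\dot G_tG_t^{-1}=\xi_t\cdot\tau/2$ and $\psi_t=\pi(G_t)\Omega$. Since $\pi(G_t)H\pi(G_t)^{-1}\psi_t=0$,

$$\frac d{dt}\log\|\psi_t\|=\mathrm{Re}\,\big\langle\rho(\xi_t)-L\,\pi(G_t)H\pi(G_t)^{-1}\big\rangle_{\psi_t}.\tag{9}$$

The rung terms commute with $\pi(G_t)$. Expanding the leg terms, the Hermitian part of the operator in (9) is $-LH$, plus three terms of type $\rho$, three of type $j$, and a remainder of norm $O(1)$. Divide $LH$ into six parts and use (8). It follows that $\|\pi(G)\Omega\|$ is bounded uniformly in $L$, with a constant depending only on the support and on finitely many derivatives of the path. By Cauchy's estimates, all vectors $\rho(f_1)\cdots\rho(f_m)\Omega$ are uniformly bounded.

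As a consequence, stable states are rotation invariant. Let $O$ be local, let $\bar O$ be the average of its translates over $|x|\le L/2$, and take $f\ge0$ equal to 1 on $[-1,1]$. The variation of $\omega'(O)$ under a rotation is proportional to $\omega'([\rho(f),\bar O])$. The vectors $\bar O\Omega$ and $\bar O^*\Omega$ converge in norm to translation invariant vectors. The invariant component of the bounded vector $\rho(f)\Omega$ is $\sum_xf(x/L)$ times a fixed vector, so it is zero. Hence the variation vanishes.

We also need a bound with an explicit constant. Put

$$K_x=-\sum_aJ_a\big(S^x_a(x)S^x_a(x+1)+S^y_a(x)S^y_a(x+1)\big),\qquad K(u)=\frac1L\sum_xu(x/L)K_x .$$

For continuous $u\ge0$ of compact support, $\delta>0$ and $L$ large,

$$K(u)\le D\int u+\delta+\delta LH.\tag{10}$$

Otherwise there would be unit vectors with $\langle H\rangle=O(1/L)$ and $\langle K(u)\rangle>D\int u+\delta$. Projecting them on $H\le L^{-1/2}$ changes them by $o(1)$ and makes $\|H\Psi\|\to0$. Average these states over translations with weight $u$. Any limit point $\omega'$ is stable, hence rotation invariant, so $\omega'(K_0)\le D$. This is a contradiction.

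Now take $\pi(G_t)=e^{\rho(f_t)}$ with $f_t$ real and scalar. The Hermitian part in (9) is $\rho(\dot f_t)-LH+\frac12K(f_t'^2)+o(1)$. We use (8) and (10), let $\delta\to0$, and minimize over paths of any duration from $0$ to $f$:

$$\limsup_{L\to\infty}\log\|e^{\rho(f)}\Omega\|\le\inf\frac12\iint\big(\chi\dot f_t^2+Df_t'^2\big)\,dx\,dt=\frac{k_*}{4\pi}\|f\|_{1/2}^2.\tag{11}$$

The infimum is the energy of the harmonic extension of $f$.

**A sum rule.** Write $\omega(m_x(t)m_0)=\int e^{i(qx-\varepsilon t)}d\mu(q,\varepsilon)$. The measure $\mu$ is positive, even in $q$, and supported on $\varepsilon\ge0$. The f-sum rule, and (7) at second order in $b$, give

$$\int_\varepsilon\varepsilon\,d\mu\le Cq^2dq,\qquad\int_\varepsilon\varepsilon^{-1}d\mu\le C\,dq\quad(\text{the latter for }|q|\le1).\tag{12}$$

The commutator function $c(x,t)=\int\cos qx\,\sin\varepsilon t\,d\mu$ obeys the Lieb-Robinson bound $|c(x,t)|\le Ce^{-\gamma(|x|-v|t|)}$.

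Let $w\ge0$ be smooth, even and supported in $|s|\le1/v_1$, where $v_1>v$. Let $\phi$ be a smooth even cutoff of small support, equal to 1 near zero and decreasing on $\mathbb R_+$. We claim that

$$\int_{\varepsilon>0}w(q/\varepsilon)\,\phi(\varepsilon)\,\varepsilon^{-2}\,d\mu<\infty.\tag{13}$$

To prove this, put

$$\Psi(r)=\frac\pi2-\int_0^\infty\phi(\varepsilon)\sin(\varepsilon r)\frac{d\varepsilon}\varepsilon,\qquad\Psi_L(x,t)=\int w(s)\,\Psi\Big(\frac{t+sx}L\Big)ds,$$

and $I(L)=\sum_x\int_0^\infty c(x,t)\Psi_L(x,t)\,dt$. The function $\Psi$ and its derivatives are bounded, and they decay rapidly as $r\to+\infty$. The difference $\Psi_L-\Psi_1$ is a Schwartz function. Sine inversion in $t$ and Poisson summation in $x$ give

$$I(L)-I(1)=\pi^2\int w(q/\varepsilon)\,[\phi(\varepsilon)-\phi(L\varepsilon)]\,\varepsilon^{-2}d\mu.\tag{14}$$

So it suffices to bound $I(L)$.

Choose $v<v_2<v_3<v_1$. Cut $\Psi_L$ off smoothly between $|x|=v_2(t+L)$ and $|x|=v_3(t+L)$, and call the result $F_t(x)$. The discarded part contributes $O(1)$ by the Lieb-Robinson bound. On the support of $F_t$ we have $(t+sx)/L\ge(1-v_3/v_1)t/L-1$, so

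$$|\hat F_t(q)|\le CL(1+L|q|)^{-4}(1+t/L)^{-3}.$$

Using $|\sin\varepsilon t|\le\varepsilon t$ and (12),

$$\Big|\sum_xc(x,t)F_t(x)\Big|\le Ct\int q^2|\hat F_t(q)|\,dq\le\frac{Ct}{L^2}\Big(1+\frac tL\Big)^{-3}.$$

The integral over $t$ is $O(1)$, and (13) follows by monotone convergence.

**Linear rays.** Let $\mu_L$ be $L^2$ times the image of $\mu$ under $(q,\varepsilon)\mapsto(Lq,L\varepsilon)$, and denote the rescaled momentum by $p$. By (12), these measures are tight over bounded ranges of $p$. Every limit point $\mu_\infty$ obeys (12), so it has no mass at $\varepsilon=0$ and its marginal is at most $C|p|dp$. The measure $\varepsilon^{-2}d\mu$ is carried to $\varepsilon^{-2}d\mu_L$ by the rescaling. Therefore (13) forces $\mu_\infty$ to vanish on $\varepsilon>v|p|$.

The limiting commutator vanishes for $|x|>v|t|$. Differentiate it $2r+1$ times at $t=0$, which the support of $\mu_\infty$ allows. We find that $\int_\varepsilon\varepsilon^{2r+1}d\mu_\infty$ is the Fourier transform of a distribution supported at $x=0$, so its density is a polynomial in $p$. Being bounded by $Cv^{2r+1}p^{2r+2}$, this polynomial is a multiple of $p^{2r+2}$.

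Thus the even moments of $u=\varepsilon/|p|$ in the measure $\varepsilon p^{-2}d\mu_\infty$ do not depend on $p$. They determine the distribution of $u\in[0,v]$, and we conclude that

$$d\mu_\infty=\int\nu(du)\,\delta(\varepsilon-u|p|)\,|p|\,dp\,d\varepsilon\tag{15}$$

for a finite measure $\nu$ on $(0,v]$. These linear modes take the place of the spin waves of the semiclassical treatment.

## 3. Current algebra mapping

Fix a free ultrafilter on the given sequence of lengths, and take all limits along it. A bounded sequence of vectors is regarded as one vector of the ultraproduct Hilbert space.

**The modular flow.** Let $\mathcal M$ be the matrix algebra of the rungs $1\le x\le L^2$, and let $d$ be its density matrix. We may assume $d$ invertible after changing $\Omega$ by less than $e^{-L}$, which affects no correlation of $\rho$ in the limit. Put $\sigma_z(X)=d^{iz}Xd^{-iz}$ and $\Delta^{is}X\Omega=\sigma_s(X)\Omega$. The KMS identity reads

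$$\omega(YX)=\omega(\sigma_i(X)Y).\tag{16}$$

Let $\mathcal K$ be the closed span of the vectors $e^{itLH}\rho(f)\Omega$. By (15) we may identify them with the functions $e^{iu|p|t}\hat f(p)$ in $L^2(\nu)\otimes L^2(|p|dp;\mathbb C^3)$. Let $K_>$ and $K_<$ be the closed real spans of those with $f$ real and supported in $x>v|t|$ and in $x<-v|t|$, respectively.

Differentiation at $t=0$ shows that $K_>$ contains $(u\,\mathrm{sgn}\,p)^r\widehat{f^{(r)}}$ for real $f\in C_c^\infty(0,\infty)$. The $r$-th derivatives are dense in $C_c^\infty(0,\infty)$ for the norm $\|\cdot\|_{1/2}$. Indeed, a functional that annihilates them is a polynomial, and dilation invariance of the norm makes it zero. Also, the even polynomials are dense in $L^2(\nu)$, and so are the odd ones. Hence $K_>$ is the closed real span of the vectors

$$\varphi(u)\big(\hat f\,1_{p>0}+\hat g\,1_{p<0}\big),$$

with $\varphi,f,g$ real and $f,g$ supported in $x>0$. The same holds for $K_<$ with $x<0$.

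These are copies of the half-line subspaces of a free chiral current. It is known that such a subspace is standard and that its symplectic complement belongs to the opposite half-line. Its modular group dilates by $e^{\pm2\pi s}$, according to the chirality [15]. In particular $\mathcal K=K_>\oplus iK_<$ as a real orthogonal sum.

Let $P$ and $P'$ be the real orthogonal projections on $\mathcal M_{\rm sa}\Omega$ and $i\mathcal M_{\rm sa}\Omega$, where $\mathcal M_{\rm sa}$ is the Hermitian part of $\mathcal M$. By the Lieb-Robinson bound, the vectors of $K_>$ are limits of vectors created by Hermitian elements of $\mathcal M$. Those of $K_<$ are likewise created by Hermitian operators commuting with $\mathcal M$. So $P=1$ on $K_>$ and $P=0$ on $iK_<$.

It follows that $P+P'$ preserves $\mathcal K$ and coincides there with the corresponding operator for $K_>$. But $P+P'=2(1+\Delta)^{-1}$ on $\mathcal M\Omega$ [14], and on $\mathcal K$ it has no eigenvalue 0 or 2. Therefore *the lattice modular group acts on $\mathcal K$ by dilations, in opposite directions for the two signs of $p$.*

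From now on we use the coordinate $y=(\log x)/2\pi$ and write $T_sf=f(\cdot-s)$. Split $\rho(f)\Omega=\xi_+(f)+\xi_-(f)$ according to the sign of $p$. With a suitable labelling,

$$\Delta^{is}\xi_\pm(f)=\xi_\pm(T_{\pm s}f).\tag{17}$$

If $\tilde f(a)$ is the Fourier transform in $y$, then $\|\xi_\pm(f)\|^2$ is the integral of $|\tilde f|^2$ against a continuous weight. In particular $\xi_\pm(T_sf)\to0$ weakly as $|s|\to\infty$.

**The limit algebra.** We must now turn the vectors $\xi_\pm$ into operators. For a sequence $X=(X_L)$ in $\mathcal M$ and $2\le p<\infty$, define in terms of Schatten norms

$$N_p(X)=\lim\max\big(\|Xd^{1/p}\|_p,\ \|X^*d^{1/p}\|_p\big).$$

Let $\mathcal I$ be the space of sequences with all $N_p$ finite, modulo those for which they all vanish. It is complete by a diagonal argument, and the $N_p$ are invariant under real $\sigma_s$. We use three standard inequalities.

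(a) For Hermitian $X$, $N_p(X)^p\le\lim\omega(|X|^p)$. This is the Araki-Lieb-Thirring inequality [19].

(b) $\log N_p$ is convex in $1/p$, by the three lines theorem for $Xd^z$. So on sets bounded in every $N_p$, convergence of $X\Omega$ and $X^*\Omega$ implies convergence in $\mathcal I$.

(c) By Hölder's inequality, $\|XYd^{1/p}\|_p\le\|Xd^{1/2p}\|_{2p}\,\|\sigma_{i/2p}(Y)d^{1/2p}\|_{2p}$.

Let $\mathcal A\subset\mathcal I$ consist of the elements having a representative with $\sigma_z(X)\in\mathcal I$ for all complex $z$. If such an $X$ has $X\Omega=0$, then $\|\Delta^tX\Omega\|^2\le\|X\Omega\|\,\|\Delta^{2t}X\Omega\|$ and $\|X^*\Omega\|=\|\Delta^{1/2}X\Omega\|$ show that every $\sigma_z(X)$ is zero in $\mathcal I$. Together with (c), this makes $\mathcal A$ a $*$-algebra on which the limit state, still written $\omega$, is faithful and obeys (16).

A translation in $y$ only changes $L$. By (a), the uniform bounds of Section 2 and a partition of unity, $N_p(\rho(f))$ is therefore bounded by a translation invariant seminorm, continuous on Schwartz space. So $\rho(f)\in\mathcal I$ is defined for Schwartz functions of $y$. Set

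$$\mathcal J_+(f)=\lim_{T\to\infty}\frac1T\sum_{s=1}^T\sigma_s\big(\rho(T_{-s}f)\big),\qquad\mathcal J_-(f)=\rho(f)-\mathcal J_+(f).\tag{18}$$

By (17), the $s$-th term creates the vector $\xi_+(f)+\xi_-(T_{-2s}f)$. The mean ergodic theorem and (b) show that the limit exists in $\mathcal I$, with $\mathcal J_\pm(f)\Omega=\xi_\pm(f)$ and $\mathcal J_\pm(f)^*=\mathcal J_\pm(\bar f)$. Comparing vacuum vectors gives $\sigma_s\mathcal J_\pm(f)=\mathcal J_\pm(T_{\pm s}f)$.

Suppose now that $\tilde f\in C_c^\infty$. Choose a real even $\varphi$ whose Fourier transform is smooth, compactly supported and equal to 1 on the support of $\tilde f$. Then $\mathcal J_\pm(f)=\int\varphi(s)\,\sigma_s\mathcal J_\pm(f)\,ds$. Applying $\sigma_z$ only replaces $\varphi$ by $\varphi(\cdot-z)$, so $\mathcal J_\pm(f)\in\mathcal A$. Relation (2) extends to these band-limited functions by (c). We work with them until further notice.

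**The commutation relations.** Define

$$A_\pm(f,g)=[\mathcal J_\pm(f),\mathcal J_\pm(g)]-\mathcal J_\pm([f,g]),\qquad B(f,g)=[\mathcal J_+(f),\mathcal J_-(g)].$$

Writing (2) for $T_{s/2}f$ and $T_{s/2}g$ and applying $\sigma_{-s/2}$, we get

$$A_+(f,g)+\sigma_{-s}A_-(f,g)+B(f,T_sg)-B(g,T_sf)=0.\tag{19}$$

Say that $X_s\to0$ weakly if $\omega(ZX_s)\to0$ for all $Z\in\mathcal A$. A product in which just one factor $\mathcal J_\pm(T_sf)$ depends on $s$ tends weakly to zero, because (16) moves that factor next to $\Omega$.

By (19), $A_+$ is then the weak limit of $-\sigma_{-s}A_-$, so it is $\sigma$-invariant. By symmetry so is $A_-$. Hence $A_-=-A_+$ and $B(f,T_sg)=B(g,T_sf)$. Replacing $g$ by $T_{-s}g$ gives $B(f,g)=\sigma_{-s}B(g,f)$ for all $s$, so $B$ is invariant as well.

The Jacobi identity gives

$$B([f,h],g)=[\mathcal J_+(f),B(h,g)]-[\mathcal J_+(h),B(f,g)]-[A_+(f,h),\mathcal J_-(g)].$$

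Apply $\sigma_s$ and let $s\to\infty$. The left side does not change, while the right side tends weakly to zero. The brackets $[f,h]$ span a dense set, so $B=0$ and the two chiralities commute. Consequently $A_+=-A_-$ commutes with all the currents, and by the Jacobi identity it is a cocycle.

Let $Z$ lie in the span of the values of $A_+$. By translation invariance,

$$\omega(ZA_+(f,g))=\int\alpha_a\big(\tilde f(a),\tilde g(-a)\big)da,$$

where $\alpha$ is a distribution with values in the bilinear forms on $\mathbb C^3$. For $e_1,e_2,e_3\in\mathbb C^3$ the cocycle identity reads

$$\alpha_{a+b}([e_1,e_2],e_3)+\alpha_{-a}([e_2,e_3],e_1)+\alpha_{-b}([e_3,e_1],e_2)=0.$$

Applying $\partial_a\partial_b$ gives $\alpha_a=\alpha^0+a\alpha^1$. The linear terms then say that $\alpha^1$ is an invariant form, hence a multiple of the scalar product.

To eliminate $\alpha^0$, note that $\omega(Z\mathcal J_+([f,g]))=0$, by invariance of $Z$ and weak convergence. So (16) gives

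$$\omega(ZA_+(f,g))=\omega\big(\mathcal J_+(f-T_if)\,Z\,\mathcal J_+(g)\big).$$

If $\tilde f$ is an approximate delta function of width $\eta$ at $a=0$, the right side is $O(\eta^{1/2})$. Thus $\alpha^0=0$. Since $\omega$ is faithful, there is a Hermitian element $\hat k$, commuting with all currents and $\sigma$-invariant, such that

$$[\mathcal J_\pm(f),\mathcal J_\pm(g)]=\mathcal J_\pm([f,g])\pm\frac{i\hat k}{4\pi}\int f\cdot g',\qquad[\mathcal J_+(f),\mathcal J_-(g)]=0.\tag{20}$$

We orient the integral so that the WZW currents with the same labelling obey (20) with $\hat k=k$.

**The correlation functions.** For every product $Y$ of currents and every polynomial $Q$,

$$\omega\big(Q(\hat k)Y\big)=\omega\big(Q(\hat k)\,W_{\hat k}(Y)\big).\tag{21}$$

We prove this by induction on the length of $Y=\mathcal J_\pm(f)Y'$. If $\tilde f(0)=0$, then $f=h-T_{\pm i}h$ with $h$ band-limited. By (16) we may replace $Y$ by $[\mathcal J_\pm(h),Y']$, which (20) reduces to shorter products. The WZW vacuum on a half-line satisfies the same KMS condition [15], so it obeys the same recursion. Both sides of (21) are continuous in the $L^2$ norm of $\tilde f$ on a fixed band, because the first factor acts on the vacuum. This removes the restriction $\tilde f(0)=0$.

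By positivity, the moments of $\hat k$ are those of a probability measure $\mathbb P$ on $\mathbb R$. We can now return to compactly supported $f_i$, which by translation invariance we may place in $x>0$:

$$\lim\omega\big(\rho(f_1)\cdots\rho(f_m)\big)=\int W_k\big(\rho(f_1)\cdots\rho(f_m)\big)\,d\mathbb P(k).\tag{22}$$

To see this, replace $f_m,f_{m-1},\dots$ successively by band-limited approximations. At each step the factors on the left create a uniformly bounded vector. Those on the right lie in $\mathcal A$, so (c) makes the error as small as we wish.

For real scalar $f$, the $2r$-th moment in (22) is $(2r-1)!!\,(\|f\|_{1/2}^2/4\pi)^r\int k^rd\mathbb P$. Applying (11) to all multiples of $f$ shows first that $\mathbb P$ has compact support, and then that $k\le k_*$ on that support.

**Quantization of the level.** Let $\zeta(x)=(1+ix)/(1-ix)$. Cut off the tails of its phase smoothly and symmetrically, to get a unimodular $\zeta_R$ equal to $\zeta$ for $|x|\le R$ and to $-1$ for $|x|\ge2R$. Consider

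$$\Gamma_t=\begin{pmatrix}t\zeta_R&1\\t^2-1&t\bar\zeta_R\end{pmatrix},\qquad G_t=\Gamma_t(\infty)^{-1}\Gamma_t,\qquad t\in\mathbb C.\tag{23}$$

The $G_t$ are loops, and $G_0=1$. From (3),

$$E(G_t)=\det\big(1-t^2\Pi\zeta_R\Pi^\perp\bar\zeta_R\Pi\big)\,\det\big(1-t^2\Pi\bar\zeta_R\Pi^\perp\zeta_R\Pi\big)\ \longrightarrow\ 1-t^2\tag{24}$$

locally uniformly as $R\to\infty$. Indeed $\|\zeta_R-\zeta\|_{1/2}\to0$, which gives Hilbert-Schmidt convergence of the off-diagonal blocks. For the Blaschke factor $\zeta$, one block is zero and the other is a partial isometry of rank one.

By the uniform bounds, $\Phi(t)=\lim\omega(\pi(G_t))$ is entire. By (4) and (22), it equals $\int e^{k\log E(G_t)}d\mathbb P$ near $t=0$. For large $R$, $E(G_t)$ has a simple zero near $t=1$. Continuing around this zero alone and back to $t=0$, we find

$$\int e^{2\pi ik}\,d\mathbb P(k)=\Phi(0)=1.$$

So $\mathbb P$ is supported on the integers. Negative integers are excluded, since they would give $\Phi$ a pole.

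Every loop is a finite product of exponentials, so (6) follows from (22) by analytic continuation, with $p_k=\mathbb P(\{k\})$. Finitely many moments of one $\rho(f)$ determine the $p_k$. Along a subsequence on which those moments converge, all ultrafilters give the same limit, and we have ordinary convergence.

**Parity of the level.** For real $t>1$, a constant diagonal conjugation turns $\Gamma_t$ into

$$g=\begin{pmatrix}t\zeta_R&\sqrt{t^2-1}\\\sqrt{t^2-1}&t\bar\zeta_R\end{pmatrix}\in SU(1,1),\qquad g(-x)=\overline{g(x)}.$$

Extend $g$ by its value at infinity around a large even ring. Since $\omega_N$ is a singlet, $\omega_N(\pi(G_t))=\omega_N(\pi(g))$. Let $\mathcal N$ be the staggered magnetization along $z$. We show by Asano's method [16] that

$$Z(\beta)=\mathrm{Tr}\big(e^{-\beta H}\pi(g)\,e^{-h\mathcal N}\big)\ne0\qquad(h>0,\ \beta\ge0).\tag{25}$$

Write each spin as $2S$ symmetrized spins 1/2, labelled by $i$. To an operator $X$ associate the polynomial $X(w,z)$ obtained by pairing $\bigotimes_i(w_i,1)$ with $X\bigotimes_i(z_i,1)$ through the $SL(2)$-invariant bilinear form. The identity gives $\prod_i(w_i-z_i)$.

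Call $X$ *admissible* if its polynomial has no zero with $|z_i|<1<|w_i|$ on the first sublattice and $|w_i|<1<|z_i|$ on the second. Nonzero products and limits of admissible operators are admissible, by Asano's contraction lemma and Hurwitz's theorem. The same lemma gives $\mathrm{Tr}X\neq0$ if there is no zero on the closed domains.

The operator $\pi(g)$ is admissible because $SU(1,1)$ preserves the unit disc. The symmetrizers are admissible by the Grace-Walsh-Szegő theorem. A Trotter factor of $e^{-\beta H}$ has, up to a constant, the polynomial

$$(w_1-z_1)(w_2-z_2)+c\,(w_1-w_2)(z_1-z_2),\qquad c>0.$$

Use $SU(1,1)$ to send $w_1$ to infinity. At a zero, $z_2$ would be a convex combination of $z_1$ and $w_2$, and so would lie in the disc, which is not allowed. Hence $e^{-\beta H}$ is admissible. Finally, a factor $e^{-h\mathcal N/2}$ on each side maps the closed domains into the open ones. This proves (25).

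Complex conjugation followed by the reflection $x\to-x$ shows that $Z(\beta)$ is real. It therefore has the sign of $Z(0)$, which is a product of spin $S$ characters. There are three kinds of factor:

- The rungs $x$ and $-x$ contribute conjugate factors, whose product is positive.
- On the rung $x=0$ the $2\times2$ matrices have trace greater than 2, so the characters are positive.
- On the rung $x=N/2$ they have trace less than $-2$, so each of the $n$ characters has the sign $(-1)^{2S}$.

We let $h\to0$, then $\beta$, $N$, $L$ and $R$ tend to infinity in this order. With (24) we arrive at

$$(-1)^{2Sn}\sum_kp_k\,(1-t^2)^k\ge0\qquad\text{for all }t>1.\tag{26}$$

The limits $t\to1$ and $t\to\infty$ give

$$k_{\min}\equiv k_{\max}\equiv2Sn\pmod2.\tag{27}$$

This completes the proof of the theorem.

**Ladders of level one.** Take $S=1/2$, $n=3$, $J_a=J$ and $J'_{a,a+1}=J'$, and put $\lambda=J/J'$. A rung has a ground doublet $\mathbf s$ separated by a gap $J'$. On the doublet $\mathbf S_a=\eta_a\mathbf s$, with $\eta=(\frac23,-\frac13,\frac23)$ and $\sum_a\eta_a^2=1$.

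Let $h=\sum_a\mathbf S_a(0)\cdot\mathbf S_a(1)$, and now let $P$ project on the doublets of both rungs. In the doublet the three products $\mathbf S_a\cdot\mathbf S_b$ have expectations $-\frac12,-\frac12,\frac14$, which gives

$$PhP=\mathbf s(0)\cdot\mathbf s(1),\qquad Ph^2P=\tfrac{15}{16}-\tfrac12\,\mathbf s(0)\cdot\mathbf s(1).$$

Hence $\|(1-P)hP\|^2=3/4$. Also $\|h\|=9/4$.

The spin 1/2 chain has energy $-e_0$ per site, with $e_0=\ln2-\frac14$ [20]. Let $\omega'$ be a translation invariant ground state of the ladder and write $-\omega'(h)=e_0+\delta$. Such a state minimizes the energy density [21]. Comparing it with the chain ground state of the doublets shows that a rung is excited with probability at most $\lambda\delta$.

The sum of the translates of $PhP$ describes a union of open chains, and an open chain of $\ell$ sites has energy at least $-\ell e_0$. So $-\omega'(PhP)\le e_0$. The Cauchy-Schwarz inequality then gives $\delta\le\sqrt{6\lambda\delta}+\frac92\lambda\delta$, and from (5)

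$$k_*^2\le2\pi^2\Big(e_0+\frac{6\lambda}{(1-9\lambda/2)^2}\Big)<8.99\qquad\text{for }J'\ge500J.\tag{28}$$

*The spin density of this ladder therefore converges to the $SU(2)_1$ current algebra.*

For any odd $n$ and $S=1/2$, the same comparison shows that in the limit of strong rungs

$$\limsup k_*^2\le\frac{2\pi^2e_0}3\Big(\sum_aJ_a\eta_a^2\Big)\Big(\sum_a\frac1{J_a}\Big),\qquad\frac{2\pi^2e_0}3<2.92,\tag{29}$$

where the $\eta_a$ are the weights of the rung doublet. If $J'_{1,2}$ is small compared with the other rung couplings, $\eta$ is close to $(1,0,\dots,0)$. The right side of (29) is then below 9 provided $\sum_{a\ge2}J_1/J_a<2$. This gives an open set of level one ladders for every odd number of legs.

## 4. Final Considerations

The Kac-Moody algebra of a ladder follows from locality, spin conservation and a finite susceptibility, without passing through the sigma model. The semiclassical angle $\theta=2\pi Sn$ reappears as the sign in (26), which comes from a single rung. The loops (23) also give a direct way to read off the level, since their expectation value at level $k$ approaches $(1-t^2)^k$.

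Several parts of the picture proposed in [3] are not settled here. The theorem concerns the smooth part of the spin density at equal times. It does not give the staggered exponent, the central charge or the logarithmic corrections, and we have not shown that level zero implies a gap. When $k_*$ allows more than one level, we have excluded neither a mixture in (6) nor a dependence on the subsequence.

The main open problem is to prove $k\le1$ for all couplings, and in particular for the isotropic three-leg ladder. Our arguments do not use the size of the rung couplings, except through $D$, and they apply equally to three decoupled spin 1/2 chains, for which $k=3$. A proof will therefore need a quantitative estimate of how the rungs lock the legs together.
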